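\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\wH}{\widehat{H}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
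\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stabilization in the Metastable Range]{Thickenings and Stabilization of Diffeomorphism Groups in the Metastable Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a closed, $\lceil d/3\rceil$-connected manifold of dimension $d\geq 6$. We prove that connected sum with $W$ gives homological stability for the diffeomorphism groups of all compact, simply connected $d$-manifolds with boundary if and only if the intersection form of $W$ is not definite. The stable range is linear and depends only on $W$. Nothing is assumed about the tangent bundle of $W$ or the torsion in its homology. As a special case we recover Perlmutter's theorem on manifolds of dimension $4n+1$, with weaker hypotheses and a slightly better range.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
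\tableofcontents

\section{Introduction}

\subsection{Main result}
All manifolds in this paper are smooth and oriented. For a compact, connected $d$-manifold $M$ with $\partial M\neq\emptyset$, write $\Diff^\partial(M)$ for the topological group of diffeomorphisms that are the identity near $\partial M$. A closed, connected $d$-manifold $W$ and a component $\partial_0M$ of the boundary determine a \emph{stabilization map}
$$s_W:\BDiff^\partial(M)\longrightarrow\BDiff^\partial(M\#W),$$
by attaching $([0,1]\times\partial_0M)\#W$ and extending diffeomorphisms by the identity. We ask for which $W$ the homomorphisms
\begin{equation}\label{eq:stab}
(s_W)_*:H_\ell(\BDiff^\partial(M\#W^{\#g});\Z)\longrightarrow H_\ell(\BDiff^\partial(M\#W^{\#(g+1)});\Z)
\end{equation}
are isomorphisms for large $g$. Perlmutter \cite[Theorem 1.1]{P1} showed that they are isomorphisms for $g\geq2\ell+3$, and epimorphisms for $g\geq 2\ell+1$, provided that $d=4n+1\geq9$, that $M$ is $2$-connected, and that
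\begin{itemize}
\item[(P)] $W$ is $(2n-1)$-connected and stably parallelizable, and $H_{2n}(W;\Z)$ is finite of odd order.
\end{itemize}
Call $W$ \emph{definite} if $4\mid d$ and $H_{d/2}(W;\Q)$ is non-zero with definite intersection form. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq6$ and let $W$ be a closed, $\lceil d/3\rceil$-connected $d$-manifold that is not definite. There are constants $a$ and $b$ such that, for every compact, simply connected $d$-manifold $M$ with non-empty boundary, the map \eqref{eq:stab} is an isomorphism when $g\geq a\ell+b$. For any $\epsilon>0$, and suitable $b=b(W,\epsilon)$, one may take
\begin{enumerate}
\item[(i)] $a=4+\epsilon$ if $W$ has signature zero, in particular whenever $4\nmid d$;
\item[(ii)] $a=2+\epsilon$ if $d=4n+1$ and $W$ is $(2n-1)$-connected.
\end{enumerate}
\end{theorem}

The theorem applies, for example, to every closed $(n-1)$-connected $(2n+1)$-manifold with $n\geq4$. The manifolds that it excludes, such as $\mathbb{HP}^2$, are all counterexamples.

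\begin{theorem}\label{thm:definite}
Let $W$ be a closed, definite, $\lceil d/3\rceil$-connected manifold of dimension $d=4m\geq8$, and let $M$ be $(S^{2m}\times S^{2m})^{\#2}$ with an open disk removed. Then the dimension of $H_2(\BDiff^\partial(M\#W^{\#g});\F_2)$ is finite for each $g$ and tends to infinity with $g$. In particular, homological stability fails.
\end{theorem}

\subsection{Doubles}
For one class of manifolds we obtain an explicit range. Throughout the paper put
$$c=\lceil d/3\rceil+1,\qquad k=d-c.$$
Let $E\subset\R^d$ be a compact, $(c-1)$-connected, non-contractible submanifold of codimension zero, built from handles of index at most $k$. Its \emph{double} is $\wH=\partial(E\times[0,1])$. Let $C$ be the closed complement of $E\times[0,1]$ in $S^{d+1}$, and let $\mu$ be the minimal number of generators of the abelian group $\{E,C\}$ of stable homotopy classes of maps. Set
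\begin{equation}\label{eq:nu}
\nu=\begin{cases}\max(1,\mu)&\text{if }\rH_*(E;\Q)=0,\\ \mu+2&\text{otherwise.}\end{cases}
\end{equation}
The \emph{genus} $g_E(M)$ is the supremum of those $g$ for which $\wH^{\#g}$ minus an open disk embeds in $M$.

\begin{theorem}\label{thm:double}
Let $d\geq6$ and let $M$ be a compact, simply connected $d$-manifold with non-empty boundary. Then $s_{\wH}:\BDiff^\partial(M)\to\BDiff^\partial(M\#\wH)$ induces an isomorphism on $H_\ell(-;\Z)$ if $g_E(M)\geq2\ell+\nu+1$, and an epimorphism if $g_E(M)\geq2\ell+\nu$.
\end{theorem}

Up to a homotopy sphere, a manifold satisfying (P) is a connected sum of doubles with $\nu=1$. This gives the following sharpening of Perlmutter's theorem.

\begin{corollary}\label{cor:P}
Let $d=4n+1\geq9$, let $W$ satisfy {\rm(P)}, and let $M$ be simply connected. Then \eqref{eq:stab} is an isomorphism for $g\geq2\ell+2$ and an epimorphism for $g\geq2\ell+1$.
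\end{corollary}

\begin{remark}
The model for all such results is the theorem of Galatius and Randal-Williams \cite{GRW1} for $W=S^n\times S^n$. It was extended to other fundamental groups by Friedrich \cite{Fr} and to twisted coefficients by Krannich \cite{Kr}, and its range was improved in some cases by Sierra \cite{Si}. We obtain nothing new for $S^n\times S^n$, and other $(n-1)$-connected $2n$-manifolds are accessible through \cite{GRW2}. Perlmutter \cite{P2} treated $W=S^p\times S^q$ with $p<q<2p-2$, for $(q-p+2)$-connected $M$ and with a range that depends on $\pi_q(S^p)$. These products are doubles with $\mu=0$, so Theorem \ref{thm:double} gives the range $g\geq2\ell+3$ for every simply connected $M$. Grey \cite{Gr} proved rational stability for block diffeomorphisms of sums of such products. For arbitrary $W$, stability is known for the subgroups of symmetric diffeomorphisms \cite{Ti}, and for mapping class groups in dimension three \cite{HW}. Instability in dimension four was found by Konno and Lin \cite{KL} using gauge theory. Our methods do not reach simply connected $5$-manifolds or $2$-connected $7$-manifolds.
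\end{remark}

\subsection{Methodology}
As in \cite{GRW1} and \cite{P1}, the main task is to show that a complex of disjoint embeddings is highly connected. Those papers compare it with a complex built from a quadratic form or a linking form. We run the induction directly on complements of polyhedra in $M$, so that no algebraic classification is needed. The geometric input is the disjunction theorem of Hatcher and Quinn, which is also used in \cite{P1}, together with Wall's embedding theorem and the $h$-cobordism theorem. From these we obtain lower bounds for the genus of three kinds of complement (Proposition \ref{prop:genus}). The induction combines a step from the proof of \cite[Theorem 3.2]{GRW1} with a comparison to unimodular sequences, in the manner of Mirzaii and van der Kallen \cite{MvdK} and Friedrich \cite{Fr}. This proves Theorem \ref{thm:double}.

A general $W$ need not be a summand of any double. We show that, unless $W$ is definite, some $W^{\#r}$ has as a summand the double of a manifold homotopy equivalent to $W$ minus a point. We then show that $s_W$ becomes a homology equivalence after infinitely many stabilizations by this double, on manifolds that already have $W$ as a summand. The idea of passing to infinite genus for such a statement comes from \cite{GRW2}. Theorem \ref{thm:definite} comes from the growth of Picard groups of orthogonal modular varieties.

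\subsection{Organization}
Sections \ref{sec:simp} and \ref{sec:alg} contain the simplicial and algebraic preliminaries. Section \ref{sec:thick} treats thickenings and disjunction, and Section \ref{sec:doubles} proves the genus estimates. The connectivity theorems are in Section \ref{sec:complexes}, and stability is deduced in Section \ref{sec:stability}. Appendix \ref{app:doubles} constructs doubles inside $W^{\#r}$, and Appendix \ref{app:definite} proves Theorem \ref{thm:definite}.

\section{Simplicial Techniques}\label{sec:simp}

We write $\#\sigma$ for the number of vertices of a simplex $\sigma$. A space is $(-1)$-connected if it is non-empty, and lower connectivity conditions are vacuous.

\begin{proposition}[{\cite[Proposition 2.5]{GRW1}}]\label{prop:link}
Let $K'\subset K$ be a full subcomplex of a simplicial complex. If $K'\cap\lk_K(\sigma)$ is $(n-\#\sigma)$-connected for each simplex $\sigma$ having no vertex in $K'$, then $|K'|\to|K|$ is $n$-connected.
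\end{proposition}

The next lemma is a form of the nerve theorem of \cite{MvdK}. Let $K$ and $U$ be simplicial complexes with a relation between their vertex sets. For a simplex $\sigma$ of $K$, let $U_\sigma\subset U$ be the full subcomplex on the vertices related to every vertex of $\sigma$. Define $K_v\subset K$ likewise for a simplex $v$ of $U$.

\begin{lemma}\label{lem:nerve}
Let $n\geq0$. The complex $K$ is $n$-connected if the following hold:
\begin{enumerate}
\item[(i)] $U$ is $n$-connected and each $U_\sigma$ is $(n-\#\sigma)$-connected;
\item[(ii)] $K_v$ is $(n-\#v+1)$-connected when $\#v\geq2$, and $(n-1)$-connected when $\#v=1$;
\item[(iii)] when $\#v=1$, every map $S^n\to|K_v|$ is null-homotopic in $|K|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a contravariant diagram on the simplices of a complex has $(m-p-1)$-connected values on $p$-simplices, then its homotopy colimit has an $m$-connected projection to the complex \cite[Proposition 2.7]{GRW1}. The space $Z=\bigcup_v|v|\times|K_v|\subset|U|\times|K|$ is a homotopy colimit both of the $|K_v|$ and of the $|U_\sigma|$. So $Z\to|K|$ is $n$-connected by (i). For each vertex $v$, attach $(n+1)$-cells to $\{v\}\times|K_v|$ to make it $n$-connected, and call the result $Z'\supset Z$. By (ii) the map $Z'\to|U|$ is $(n+1)$-connected, so $Z'$ is $n$-connected. By (iii) the map $Z\to|K|$ extends over $Z'$. Hence $|K|$ is $n$-connected.
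\end{proof}

We pass from discrete complexes to semi-simplicial spaces by the argument of \cite[Section 5]{GRW1}. Let $\cX_0$ be a Hausdorff space and let $\cX_p\subset\cX_0^{p+1}$ be open subsets that form a semi-simplicial space under omission of entries. For $\cS\subset\cX_0$, let $K_\bullet$ be the semi-simplicial \emph{set} of simplices with entries in $\cS$. For $x\in\cX_p$, let $K_\bullet(x)$ consist of those $\tau\in K_\bullet$ for which the concatenation $(x,\tau)$ is a simplex.

\begin{lemma}\label{lem:discrete}
If $K_\bullet$ is $n$-connected and $K_\bullet(x)$ is $(n-p-1)$-connected for all $p$ and all $x\in\cX_p$, then $|\cX_\bullet|$ is $n$-connected.
\end{lemma}

\begin{proof}
The pairs $(x,\tau)$ form a bi-semi-simplicial space with $Y_{p,q}$ open in $\cX_p\times K_q$. The map $|Y_{p,\bullet}|\to\cX_p$ is a Serre microfibration with fibres $|K_\bullet(x)|$, and so it is $(n-p)$-connected \cite[Propositions 2.6 and 2.8]{GRW1}. Thus $|Y_{\bullet,\bullet}|\to|\cX_\bullet|$ is $n$-connected. The straight-line homotopy in the simplices $(x,\tau)$ deforms it to a map that factors through $|K_\bullet|$.
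\end{proof}

\section{Algebraic Structures}\label{sec:alg}

\subsection{Stable rank}
Let $R$ be a non-zero ring whose additive group is finitely generated. Put $t=1$ if $R$ is finite and $t=3$ otherwise. By Bass \cite{Ba}, $R$ has stable rank $1$ in the first case and at most $2$ in the second. For $\rho\geq t$ this has two consequences. If $y_1,\dots,y_\rho,z$ generate $R$ as a right ideal, then so do $y_1+za_1,\dots,y_\rho+za_\rho$ for suitable $a_i\in R$. Also, $\GL_\rho(R)$ acts transitively on unimodular rows of length $\rho$.

\begin{lemma}\label{lem:exchange}
Let $D$ be a right $R$-module and let $x:D\to R^\rho$ and $y:D\to R$ be epimorphisms, with $\rho\geq t$. There is a homomorphism $w:R^\rho\to D$ such that $xw$ is invertible and $yw=(1,0,\dots,0)$.
\end{lemma}

\begin{proof}
Choose a section $(w_1,\dots,w_\rho)$ of $x$. Since $D$ is generated by the $w_i$ and $\Ker x$, there is $w'\in\Ker x$ such that $yw_1,\dots,yw_\rho,yw'$ generate $R$. Replacing $w_i$ by a suitable $w_i+w'a_i$ gives a section $w$ for which $yw$ is unimodular. Now compose $w$ with an element of $\GL_\rho(R)$.
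\end{proof}

\subsection{The unimodular complex}
Let $\cV$ be a set and suppose that each $u\in\cV$ is assigned a homomorphism $p_u:D\to R$. Let $U(D,\cV)$ be the complex whose simplices are the finite non-empty sets $v\subset\cV$ for which $p_v=(p_u)_{u\in v}:D\to R^v$ is onto. A \emph{frame of length $\rho$} for $(D,\cV)$ is an epimorphism $x:D\to R^\rho$ such that, for every $A\in\GL_\rho(R)$, each coordinate of $Ax$ equals some $p_u$. We need only the following weak variant of van der Kallen's theorem \cite{vdK}.

\begin{proposition}\label{prop:unimodular}
Let $\nu\geq\max(1,t-1)$. If $(D,\cV)$ has a frame of length $\rho\geq2n+\nu+2$, then $U(D,\cV)$ is $n$-connected.
\end{proposition}

\begin{proof}
First note a consequence of Lemma \ref{lem:exchange}. Given a frame $x$ of length $\rho\geq t$ and an epimorphism $y:D\to R$, the last $\rho-1$ coordinates of $(xw)^{-1}x$ restrict to a frame for $(\Ker y,\cV)$.

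We induct on $n$, the case $n=-1$ being clear. Let $x$ be the given frame. Choose $u\in\cV$ with $p_u=x_\rho$ and $w_0\in D$ with $x(w_0)=(0,\dots,0,1)$. Put $\cV_0=\{u'\in\cV:p_{u'}(w_0)=0\}$. The full subcomplex $U(D,\cV_0)$ lies in the link of $u$, so its inclusion is null-homotopic. It meets the link of a simplex $v$ in $U(\Ker p_v,\cV_0)$. Let $j=\#v\leq n+1$. Since $\rho-j\geq\nu+1\geq t$, we may apply the first paragraph $j$ times to the frame $(x_1,\dots,x_{\rho-1})$ for $(D,\cV_0)$. This gives a frame for $(\Ker p_v,\cV_0)$ of length $\rho-1-j\geq2(n-j)+\nu+2$. By induction and Proposition \ref{prop:link}, the inclusion of $U(D,\cV_0)$ is $n$-connected, and the result follows.
\end{proof}

\section{Thickenings and Disjunction}\label{sec:thick}

If $W$ is a homotopy sphere then $s_W$ is a homotopy equivalence, because $W\#(-W)\cong S^d$. This disposes of $d=7$, and for all other $d\geq6$ we have
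$$3\leq c\leq k\leq2c-3.$$
For a manifold $Y$ with boundary, $Y^m$ denotes the boundary connected sum of $m$ copies of $Y$. Embeddings of codimension zero preserve orientation, and corners are smoothed without comment.

\subsection{Thickenings}
\begin{defn}
For $e\geq d$, an \emph{$e$-thickening} is a compact, $(c-1)$-connected $e$-manifold built from handles of index at most $k$. It is \emph{trivial} if it embeds in $\R^e$. When $e=d$ we say \emph{thickening}.
\end{defn}

The boundary of an $e$-thickening is simply connected, since $k\leq e-3$. Conversely, by Smale's theorem on minimal handle decompositions \cite{Sm}, a compact $(c-1)$-connected $e$-manifold with simply connected boundary and no cohomology above degree $k$ is an $e$-thickening. By the Freudenthal theorem an $e$-thickening $Y$ has the homotopy type of a suspension, and $[Y,B]=\{Y,B\}$ for every $(c-1)$-connected space $B$.

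We quote two embedding theorems.

\begin{theorem}[Stallings, Wall \cite{W2}]\label{thm:wall}
Let $J$ be a finite connected complex of dimension at most $k\leq d-3$. Every $(2k-d+1)$-connected map from $J$ to a $d$-manifold is homotopic to a homotopy equivalence onto a compact codimension zero submanifold $Y$ with $\pi_1(\partial Y)\cong\pi_1(Y)$.
\end{theorem}

Since $2k-d+1\leq c-2$, this applies whenever source and target are $(c-1)$-connected. Then $Y$ is a thickening, and we say that it \emph{thickens} the map.

\begin{theorem}[Hatcher--Quinn \cite{HQ}, Goodwillie--Klein \cite{GK}]\label{thm:lift}
Let $Z\subset Z'$ be compact $e$-manifolds, with $Z'$ obtained from $Z$ by attaching handles of index at least $c$. Let $Y$ be an $e$-thickening, and let $f:Y\to Z$ be homotopic in $Z'$ to an embedding $\psi$. Then $f$ is homotopic in $Z$ to an embedding that is isotopic to $\psi$ in $Z'$.
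\end{theorem}

Indeed, \cite[Theorem E]{GK} with $r=1$ states the following. If $Y$ has handle dimension $p$ and $Q\subset Z'$ has handle dimension $q$ relative to $Q\cap\partial Z'$, then the square formed by the spaces of embeddings and of maps from $Y$ to $Z'\setminus Q$ and to $Z'$ is $(2e-2p-q-3)$-cartesian. Here $p\leq k$ and $q\leq e-c$, so this number is at least $2c-k-3\geq0$.

\begin{corollary}\label{cor:trivial}
Let $Y$ and $T$ be $e$-thickenings, with $T$ trivial.
\begin{enumerate}
\item[(i)] Let $N$ be a compact $e$-manifold with boundary. If the projection to $N$ of a map $f:Y\to N\bs T$ is homotopic to an embedding, then so is $f$.
\item[(ii)] If $Y$ is trivial, then every map $Y\to T$ is homotopic to an embedding, and every homotopy equivalence $Y\to T$ is homotopic to a diffeomorphism.
\end{enumerate}
\end{corollary}

\begin{proof}
By Smale's theorem $D^e$ is obtained from $T$ by attaching handles of index greater than $c$. Apply Theorem \ref{thm:lift} to $N\bs T\subset N\bs D^e\cong N$ and to $T\subset D^e$. If an embedding $Y\to\Int T$ is a homotopy equivalence, then its complement is a simply connected $h$-cobordism, and so the embedding is isotopic to a diffeomorphism.
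\end{proof}

\subsection{Disjunction}
Let $N$ be a compact, simply connected $d$-manifold. A subset $L\subset N$ is \emph{thin} if it is a finite union of smoothly embedded simplices of dimension at most $k$ and meets $\partial N$ in finitely many points. By general position, $N\setminus L\to N$ is then $(c-1)$-connected. Two thin sets are \emph{transverse} if their simplices, including faces, are transverse. A thickening $Y$ is a smooth regular neighborhood of a thin set, called a \emph{core}. Thus $Y$ can be shrunk into any neighborhood of its core, by an isotopy fixing the core.

\begin{lemma}\label{lem:exhaust}
Let $L\subset N$ be thin. Every compact subset of $\Int N\setminus L$ lies in a compact, simply connected, codimension zero submanifold of $\Int N\setminus L$. If $L\subset\Int N$, then every compact subset of $N\setminus L$ lies in a compact, simply connected submanifold $Z\subset N\setminus L$ that contains $\partial N$ and from which $N$ is obtained by attaching handles of index at least $c$.
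\end{lemma}

\begin{proof}
For the second statement, choose a fine triangulation of $N$ whose $(c-1)$-skeleton misses $L$. Let $Z$ be a regular neighborhood of the union of this skeleton, $\partial N$, and the simplices that meet the given compact set. It contains the $2$-skeleton, and the remaining simplices give the handles. For the first statement, use a slightly smaller copy of $N$ and omit its boundary from the union.
\end{proof}

We say that a map is \emph{homotopic off $L$} if it is homotopic to one whose image misses $L$, and similarly for isotopies.

\begin{proposition}\label{prop:disjunction}
Let $L_1,\dots,L_m\subset\Int N$ be pairwise transverse thin sets, with union $L$.
\begin{enumerate}
\item[(i)] An embedding of a thickening in $N$ that is homotopic off each $L_j$ is isotopic off $L$.
\item[(ii)] The map $H_i(N,N\setminus L)\to\bigoplus_jH_i(N,N\setminus L_j)$ is an isomorphism for $i\leq2c-2$.
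\end{enumerate}
\end{proposition}

\begin{proof}
Put $A=L_1\cup\dots\cup L_{m-1}$ and $B=L_m$. The set $A\cap B$ has codimension at least $2c$, so the inclusion of $(N\setminus A)\cup(N\setminus B)$ in $N$ is $(2c-1)$-connected. Part (ii) follows by induction from the Mayer--Vietoris sequence. The inclusions of $N\setminus L$ in $N\setminus A$ and in $N\setminus B$ are $(c-1)$-connected. So, by the Blakers--Massey theorem, the map from $N\setminus L$ to the homotopy pullback of $N\setminus A\to N\leftarrow N\setminus B$ is $(2c-3)$-connected. As $k\leq2c-3$, induction shows that the embedding in (i) is homotopic off $L$. Now apply Lemma \ref{lem:exhaust} and Theorem \ref{thm:lift}.
\end{proof}

\begin{lemma}\label{lem:pullback}
Let $\pi:N'\to N$ be a $c$-connected map from a $d$-manifold, which is a diffeomorphism over a neighborhood of a thin set $L\subset\Int N$. Let $f:Y\to N'$ be a map from a thickening. If $\pi f$ is homotopic off $L$, then $f$ is homotopic off $\pi^{-1}L$.
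\end{lemma}

\begin{proof}
The manifold $N$ is the homotopy pushout of $N'\leftarrow N'\setminus\pi^{-1}L\to N\setminus L$. The left map is $(c-1)$-connected. The right map is $c$-connected by excision, all spaces being simply connected. So the square is $(2c-2)$-cartesian, and $k\leq2c-2$.
\end{proof}

\section{Doubles}\label{sec:doubles}

\subsection{Basic definitions}
Fix a non-contractible trivial thickening $E\subset\R^d$, put $I=[0,1]$, and let $C$ and $\wH=\partial(E\times I)=\partial C$ be as in the introduction. By Alexander duality $C$ is a trivial $(d+1)$-thickening. Let $R=\{C,C\}$. With $t$ as in Section \ref{sec:alg}, the number \eqref{eq:nu} is $\nu=\max(1,\mu+t-1)$.

By Theorem \ref{thm:wall} and Corollary \ref{cor:trivial} we have $C\cong\Lambda\times I$ for a trivial thickening $\Lambda$. Regard $E=E\times\{0\}$ and $\Lambda=\Lambda\times\{0\}$ as submanifolds of $\wH$. Shrinking $\Lambda$ if necessary, let $H\subset\wH$ be the complement of an open disk that misses both. The inclusion $E\to C$ is null-homotopic, since it factors through a half-space, and $\Lambda\to C$ is an equivalence. The Mayer--Vietoris sequence of $S^{d+1}=(E\times I)\cup C$ then gives $H\simeq E\vee\Lambda$. Write $\iota:C\simeq\Lambda\subset H$. Since $H$ is obtained from $E$ by attaching handles of index at most $k$, we may choose a core of $H$ that contains a core of $E$.

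In this section $N$ is a compact, simply connected $d$-manifold with non-empty boundary. We write $\pi:N\bs H^m\to N$ for the retraction that collapses $H^m$. An embedding $\varphi:H\to\Int N$ gives a decomposition $N=N_1\#\wH\cong N_1\bs H$. Its \emph{small core} $L_\varphi$ is the image of the core of $E$. Its \emph{functional} $p_\varphi\in\{N,C\}$ is the collapse $N\to\wH$ followed by the inclusion $\wH\subset C$. An embedding of $H^m$ has in the same way a functional with values in $C^m$, whose coordinates are the functionals of the summands.

The complement of the core of $E$ in $\wH$ is diffeomorphic to the interior of $E\times\{1\}$, whose reduced homology is the kernel of $\rH_i(\wH)\to\rH_i(C)$ for $i<d$. By excision, and because $E$ embeds in $S^d$, we obtain two facts.
\begin{itemize}
\item[(D1)] For $i<d$ there is an isomorphism $H_i(N,N\setminus L_\varphi)\cong\rH_i(C)$, under which the natural map from $\rH_i(N)$ is induced by $p_\varphi$.
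\item[(D2)] There is a $c$-connected embedding $N\setminus L_\varphi\to N_1$ that is the identity outside $\varphi(H)$.
\end{itemize}

\begin{defn}
Let $D(N)\subset\{C,N\}$ be the set of stable classes represented by embeddings $C\to N\times\R$.
\end{defn}

By Corollary \ref{cor:trivial}(ii), the elements of $R$ and the pinch map $C\to C\bs C$ are represented by embeddings. Any finite set of embeddings in $N\times\R$ can be made disjoint by translation. So $D(N)$ is a right $R$-module. It contains $\varphi\iota$ for every embedding $\varphi$ of $H$, since $C\cong\Lambda\times I$. Each $y\in\{N,C\}$ gives a homomorphism $D(N)\to R$, and $p_\varphi(\varphi\iota)=1$.

\subsection{Modifying embeddings}
The first lemma is an analogue of the handle slides used by Wall in \cite{W1}.

\begin{lemma}\label{lem:slide}
Let $\varphi:H^m\to\Int N$ be an embedding and let $w\in D(N)^m\subset\{C^m,N\}$ be such that $p_\varphi w\in\GL_m(R)$. There is a diffeomorphism $\Phi$ of $N$ such that $y\Phi\varphi\iota=yw$ for every $y\in\{N,C\}$ that vanishes on $\varphi(E^m)$.
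\end{lemma}

\begin{proof}
Write $N=N_1\#\wH^{\#m}$ and let $V=(N_1\times I)\bs C^m$, the sum being formed in $N_1\times\{1\}$. The upper face of $V$ is $N$. Stably, its inclusion $q:N\to V$ is the projection $N_1\vee E^m\vee C^m\to N_1\vee C^m$. So any $y$ as in the statement has the form $\bar yq$.

Represent the components of $w$ by disjoint embeddings of $C$ in a collar of the upper face, and join them by tubes to $N_1\times[0,\epsilon]$. This gives an embedding $V\to V$ that is the identity on $N_1\times\{0\}$ and represents $qw$ on $C^m$. It is a homology equivalence because $p_\varphi w$ is invertible. Its complement is simply connected, because the handles of $C^m$ have codimension at least three. So the complement is an $h$-cobordism between two copies of $N$, trivialized along the boundary. Hence the embedding is homotopic to a diffeomorphism $\Psi$ of $V$ that preserves the upper face. Let $\Phi$ be the restriction of $\Psi$ to that face. Then $y\Phi\varphi\iota=\bar y\Psi q\varphi\iota=\bar yqw=yw$.
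\end{proof}

\begin{lemma}\label{lem:shear}
Let $N^+=N\bs H^m$ and let $L\subset\Int N^+$ be a thin set such that $\rH_i(\Lambda^m)\to H_i(N^+,N^+\setminus L)$ is an isomorphism for $i\leq2c-2$. For every embedding $\psi:Y\to N$ of a thickening, there is an embedding $\psi':Y\to N^+\setminus L$ with $\pi\psi'\simeq\psi$.
\end{lemma}

\begin{proof}
Put $Z=N\bs\Lambda^m\subset N^+$, and let $P$ be the homotopy pullback of $Z\to N^+\leftarrow N^+\setminus L$. Both maps are $(c-1)$-connected. So $P$ is simply connected, and the relative Serre spectral sequence shows that $H_i(Z,P)\to H_i(N^+,N^+\setminus L)$ is an isomorphism for $i\leq2c-2$. In this range, therefore, the map
$$\rH_i(N)\oplus\rH_i(\Lambda^m)=\rH_i(Z)\longrightarrow H_i(Z,P)$$
is an isomorphism on the second summand. For $i\leq2c-3$ its kernel is $\rH_i(P)$, and this kernel projects isomorphically to $\rH_i(N)$. Thus $P\to Z\to N$ is $(2c-3)$-connected, and $\psi$ lifts to $P$ up to homotopy. We obtain a map $f:Y\to Z$ with $\pi f\simeq\psi$ that is homotopic off $L$ in $N^+$. By Corollary \ref{cor:trivial}(i) it is homotopic to an embedding, and by Proposition \ref{prop:disjunction}(i) this embedding is isotopic off $L$.
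\end{proof}

\subsection{The genus of a complement}
\begin{proposition}[Cancellation]\label{prop:cancel}
If $g_E(N\bs H^j)\geq g$ and $g-j\geq\nu$, then $g_E(N)\geq g-j$.
\end{proposition}

\begin{proof}
It suffices to treat $j=1$, so that $g\geq\mu+t$. Let $N^+=N\bs H$, and let $y$ and $L$ be the functional and the small core of the summand $H$. Choose an embedding $\varphi:H^g\to\Int N^+$. Restricting $y\varphi$ to the $g$ copies of $E$ defines a homomorphism $\Z^g\to\{E,C\}$. Its image is generated by $\mu$ elements, so $\Z^g$ has a basis whose first $t$ members lie in the kernel. By Corollary \ref{cor:trivial}(ii) the change of basis is realized by a diffeomorphism of $E^g$. This induces a diffeomorphism of $\partial(E^g\times I)=\wH^{\#g}$, which after an isotopy preserves $H^g$. So we may assume that $y$ vanishes on the first $t$ copies of $E$.

Apply Lemma \ref{lem:exchange} to $D(N^+)$, to the functional of the first $t$ copies of $H$, and to $y$. Then apply Lemma \ref{lem:slide} to the resulting $w$. After replacing $\varphi$ by $\Phi\varphi$, the restriction of $y$ to the first copy of $\Lambda$ is an equivalence. Use the first copy of $H$ to write $N^+=N'\bs H$ with $H^{g-1}\subset N'$. By (D1) and Lemma \ref{lem:shear}, $H^{g-1}$ embeds in $N^+\setminus L$, and by (D2) this embeds in $N$.
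\end{proof}

\begin{proposition}\label{prop:genus}
Suppose that $g_E(N)\geq g$ and $g-j\geq\nu$. Let $\varphi_1,\dots,\varphi_j$ be embeddings of $H$ in $\Int N$ with pairwise transverse cores. Then $g_E(N\setminus L)\geq g-j$ in each of the following cases.
\begin{enumerate}
\item[(a)] The cores are disjoint, and $L$ is their union.
\item[(b)] The map $(p_{\varphi_1},\dots,p_{\varphi_j}):D(N)\to R^j$ is onto, and $L$ is the union of the small cores.
\item[(c)] The small core of $\varphi_1$ and the cores of $\varphi_2,\dots,\varphi_j$ are disjoint, and $L$ is the union of all $j$ cores.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Shrink the embeddings until they are disjoint and apply Proposition \ref{prop:cancel}.

(b) Put $y=(p_{\varphi_1},\dots,p_{\varphi_j})$ and choose $w\in D(N)^j$ with $yw=1$. Let $\varphi$ be the inclusion of the second summand of $N^+=N\bs H^j$. On $N^+$, the functionals $y$ vanish on $\varphi(H^j)$, and $w'=w+\varphi\iota$ satisfies $p_\varphi w'=1=yw'$. Lemma \ref{lem:slide} therefore gives a second identification $N^+\cong N\bs H^j$, in which $y$ restricts to an equivalence on $\Lambda^j$. By (D1) and Proposition \ref{prop:disjunction}(ii), Lemma \ref{lem:shear} applies to $L$. So $H^g$ embeds in $N^+\setminus L$, which in the first identification is $(N\setminus L)\bs H^j$. Now use Lemma \ref{lem:exhaust} and Proposition \ref{prop:cancel}.

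(c) Use $\varphi_1$ to write $N=N_1\#\wH$, so that $g_E(N_1)\geq g-1$. Let $L'$ be the union of the cores of $\varphi_2,\dots,\varphi_j$. Shrink these embeddings into $\Omega=N\setminus L_{\varphi_1}$, and regard $\Omega$ as a subset of $N_1$ by (D2). By (a) there is an embedding $H^{g-j}\to N_1\setminus L'$. It is isotopic in $N_1$ to an embedding $\psi$ into $N\setminus\varphi_1(H)$, which is the complement of a disk in $N_1$. By Lemma \ref{lem:pullback}, $\psi$ is homotopic off $L'$ in $\Omega$, and hence in $N$. It also misses the core of $\varphi_1$. By Proposition \ref{prop:disjunction}(i) it is isotopic off $L$.
\end{proof}

\subsection{Doubles and general summands}
Let $W$ be a closed, $(c-1)$-connected $d$-manifold that is not a homotopy sphere, and let $X$ be $W$ minus an open disk. By Poincar\'e duality $X$ is a thickening. By Theorem \ref{thm:wall} and Corollary \ref{cor:trivial}(ii) there is a trivial thickening $E\simeq X$, unique up to diffeomorphism. The following is proved in Appendix \ref{app:doubles}.

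\begin{theorem}\label{thm:exist}
Let $E\simeq X$. If $W$ is not definite, then $g_E(X^r)\geq1$ for some $r$. If $W$ has signature zero, then for each $\delta>0$ there is $r\geq 1$ with $g_E(X^r)\geq(\frac12-\delta)r$.
\end{theorem}

Copies of this double can be used to separate embeddings of $X$.

\begin{lemma}\label{lem:separate}
Let $E\simeq X$. For $i=1,\dots,a$, let $L_i\subset\Int N$ be thin and let $\psi_i:X\to N\setminus L_i$ be an embedding. For some $m$ there are pairwise disjoint embeddings $\psi_i':X\to(N\bs H^m)\setminus L_i$.
\end{lemma}

\begin{proof}
We first find disjoint embeddings with $\pi\psi_i'\simeq\psi_i$, by induction on $a$. Suppose that the first $j=a-1$ have been found in $N_1=N\bs H^{m}$, and join them by tubes to get a submanifold $Y\cong X^j$. Let $f:Y\to N_1\bs E^j$ be the sum of the inclusion and a homotopy equivalence $Y\to E^j$. By Corollary \ref{cor:trivial}(i) we may take $f$ to be an embedding. Let $L$ be its core, regarded as a subset of $N^+=N_1\bs H^j$. For $i<d$, the map
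$$\rH_i(\Lambda^j)\longrightarrow H_i(N^+,N^+\setminus L)\cong H^{d-i}(Y)$$
takes a class to the pullback along $f$ of its Poincar\'e dual. These dual classes vanish on $N_1$, and by (D1) they restrict isomorphically to $H^{d-i}(E^j)$. So the map is an isomorphism. Lemma \ref{lem:shear} gives $\psi_a'$ missing $L$, and we shrink $f(Y)$ away from it. This completes the induction.

By Lemma \ref{lem:pullback}, each $\psi_i'$ is homotopic off $L_i$. For each $i$ in turn, perturb the other embeddings so that their cores are transverse to $L_i$. Then use Proposition \ref{prop:disjunction}(i) to isotope $\psi_i'$ off the union of $L_i$ and these cores, and shrink the other embeddings away from it.
\end{proof}

\section{Complexes of Embeddings}\label{sec:complexes}

\subsection{The semi-simplicial space}
We use the construction of \cite{GRW1} and \cite{P1}. Let $Y$ be either $H$ or $X$. Attach $[0,1]\times D^{d-1}$ to $\partial Y$ along $\{1\}\times D^{d-1}$ to form $\bar Y$, and extend the core of $Y$ by an arc that runs along $[0,1]\times\{0\}$. Let $N$ be a $d$-manifold with a boundary chart $[0,1)\times\R^{d-1}\subset N$. A \emph{tethered embedding} is an embedding $\bar Y\to N$ which near $\{0\}\times D^{d-1}$ has the form $(s,z)\mapsto(s,\lambda z+\beta e_1)$ with $\lambda>0$, and which otherwise maps to the interior. We call $\beta$ its \emph{position}.

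Let $\cX^Y_p(N)$ be the space of $(p+1)$-tuples of tethered embeddings with increasing positions and disjoint cores. By shrinking towards the cores, it is weakly equivalent to the subspace in which the whole images are disjoint.

A set $\cS\subset\cX^Y_0(N)$ is \emph{generic} if distinct members have distinct positions and transverse cores, and if, for some $\beta_0$, it is dense among the embeddings of position greater than $\beta_0$. Generic sets exist: run through a countable basis of open sets and apply transversality. The members of a generic set whose position exceeds a given number again form a generic set.

Fix a generic set. For thin $L\subset N$, let $K^Y(L)$ be the complex whose simplices are the finite non-empty subsets of $\cS$ with cores disjoint from each other and from $L$. We write $L\cup\sigma$ for the union of $L$ and the cores of a simplex $\sigma$. Since $k+1<d$, arcs can be moved off thin sets by general position. In particular, removing the tethers does not affect which thickenings embed in a complement, and any embedding of $Y$ in $\Int N\setminus L$ can be tethered and then approximated by a vertex of $K^Y(L)$.

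\subsection{Embeddings of a double}
\begin{theorem}\label{thm:conn}
Let $N$ be compact and simply connected, let $L\subset N$ be thin, and put $O=\Int N\setminus L$. If $g_E(O)\geq2n+\nu+2$, then $K^H(L)$ is $n$-connected.
\end{theorem}

\begin{proof}
We induct on $n$, for all $L$ at once. For $n=-1$ the complex is non-empty because $\nu\geq1$. Let $n\geq0$, and put $g=2n+\nu+2$ and $K=K^H(L)$. By Lemma \ref{lem:exhaust}, Proposition \ref{prop:genus} applies to $O$. Its hypothesis $g-j\geq\nu$ holds for all $j\leq n+2$.

A vertex $u$ of $K$ can be shrunk to an embedding of $H$ in $O$, and so it has a functional $p_u:D(O)\to R$. Let $\cV$ be the vertex set of $K$ and let $U=U(D(O),\cV)$. Relate a vertex $u$ of $U$ to a vertex $\varphi$ of $K$ if the small core of $u$ misses the core of $\varphi$. We check the conditions of Lemma \ref{lem:nerve}.

(i) Let $\sigma$ be a simplex of $K$ with $j\leq n+1$ vertices. We allow $\sigma=\emptyset$, in which case $U_\sigma=U$. By Proposition \ref{prop:genus}(a), $H^{g-j}$ embeds in the complement of $L\cup\sigma$. Let $x:D(O)\to R^{g-j}$ be its functional. By Corollary \ref{cor:trivial}(ii), each $A\in\GL_{g-j}(R)$ is realized by a diffeomorphism of $C^{g-j}$. Reparametrizing by the inverse of its restriction to the boundary, isotoped so as to preserve $H^{g-j}$, gives an embedding with the same image and with functional $Ax$. So each coordinate of $Ax$ is the functional of a vertex of $U_\sigma$, and $x$ is a frame. By Proposition \ref{prop:unimodular}, $U_\sigma$ is $(n-j)$-connected.

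(ii) Let $v$ be a simplex of $U$ with $j\leq n+2$ vertices, and let $L_v$ be the union of its small cores. Then $K_v=K^H(L\cup L_v)$, and $g_E(O\setminus L_v)\geq g-j$ by Proposition \ref{prop:genus}(b). For $j\geq2$ we have $g-j\geq2(n-j+1)+\nu+2$, and for $j=1$ we have $g-1\geq2(n-1)+\nu+2$. The induction hypothesis gives the required connectivity.

(iii) Let $v$ be a vertex. The full subcomplex $K'=K^H(L\cup v)$ of $K_v$ lies in the link of $v$ in $K$, so $K'\to K$ is null-homotopic. Let $\sigma$ be a simplex of $K_v$ with $j\leq n+1$ vertices. Its link meets $K'$ in $K^H(L\cup v\cup\sigma)$. By Proposition \ref{prop:genus}(c), the corresponding complement has genus at least $g-j-1\geq2(n-j)+\nu+2$, so this complex is $(n-j)$-connected. By Proposition \ref{prop:link}, every map $S^n\to|K_v|$ deforms into $|K'|$.
\end{proof}

\begin{corollary}\label{cor:conn}
If $N$ is compact and simply connected and $g_E(N)\geq2n+\nu+2$, then $|\cX^H_\bullet(N)|$ is $n$-connected.
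\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:discrete}. For a $p$-simplex $x$ with $p\leq n$, let $L$ be the union of its cores. Then $K_\bullet(x)$ is $K^H(L)$, formed from the members of $\cS$ whose positions exceed those of $x$. It is $(n-p-1)$-connected by Proposition \ref{prop:genus}(a) and Theorem \ref{thm:conn}.
\end{proof}

\subsection{Embeddings of a general summand}
Now take $E\simeq X$. Let $N$ be compact and simply connected, and put $N_\infty=\bigcup_mN\bs H^m$, the sums being formed away from the boundary chart. Let $\cX^+_\bullet\subset\cX^X_\bullet$ consist of the simplices for which $X$ still embeds in the complement of the cores. This is an open condition, and it passes to faces.

\begin{theorem}\label{thm:contractible}
If $X$ embeds in $N$, then $|\cX^+_\bullet(N_\infty)|$ is weakly contractible.
\end{theorem}

\begin{proof}
Let $L\subset N_\infty$ be a thin set such that $X$ embeds in $O=\Int N_\infty\setminus L$. Let $K^+\subset K^X(L)$ consist of the simplices $\sigma$ for which $X$ embeds in the complement of $L\cup\sigma$. By Lemma \ref{lem:discrete} it suffices to show that every such $K^+$ is contractible.

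Let $S\subset K^+$ be a finite subcomplex. For each $\sigma\in S\cup\{\emptyset\}$, choose an embedding $\psi_\sigma:X\to O$ that misses the cores of $\sigma$. By Lemma \ref{lem:exhaust}, these embeddings and the cores of the vertices of $S$, without their tethers, lie in the interior of a compact, simply connected $N_0\subset O$. Moreover, $O$ contains $N_0\bs H^m$ for every $m$. Apply Lemma \ref{lem:separate} to the list in which each $\psi_\sigma$ occurs twice. After tethering and approximating, we obtain vertices $v_\sigma$ and $v'_\sigma$ of $K^X(L)$. Their cores are all pairwise disjoint, and those of $v_\sigma$ and $v_\sigma'$ miss the cores of $\sigma$.

For $\tau\in S\cup\{\emptyset\}$, the set $\Delta_\tau=\tau\cup\{v_\sigma:\sigma\supset\tau\}$ is a simplex of $K^+$, because its cores miss that of $v'_\tau$. In particular $K^+\neq\emptyset$. Triangulate $|S|\times I$ with $S$ at the bottom and its barycentric subdivision at the top, so that each simplex is spanned by some $\tau$ and the barycenters of a chain of simplices containing $\tau$. Sending the barycenter of $\sigma$ to $v_\sigma$ defines a homotopy in $K^+$ from the inclusion of $S$ to a map into the simplex $\Delta_\emptyset$.
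\end{proof}

\section{Homological Stability}\label{sec:stability}

\subsection{The semi-simplicial resolution}
Let $\cM=\coprod_N\BDiff^\partial(N)$, where $N$ runs over the compact, simply connected manifolds with boundary $\partial M$, up to diffeomorphism relative to the boundary. For $Y=H$ or $X$, form the Borel constructions
$$\mathcal Z_p=\coprod_N\cX^Y_p(N)/\!\!/\Diff^\partial(N),\qquad\mathcal Z_{-1}=\cM.$$
Cutting out the embedded copies of $\bar Y$ gives weak equivalences $\mathcal Z_p\simeq\cM$, under which the augmentation and all face maps are homotopic to the stabilization map $s$. This is a consequence of isotopy extension and holds for any summand; see \cite[Section 6]{GRW1}, and \cite{Kr} for general $Y$. So, in the spectral sequence
\begin{equation}\label{eq:ss}
E^1_{p,q}=H_q(\mathcal Z_p)\Longrightarrow H_{p+q+1}(\mathcal Z_{-1},|\mathcal Z_\bullet|),\qquad p\geq-1,
\end{equation}
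the differential $d^1:E^1_{p,q}\to E^1_{p-1,q}$ is $s_*$ for even $p$ and zero for odd $p$. The same holds after restriction to unions of components that are preserved by the face maps.

\subsection{Stabilization by a double}
\begin{proof}[Proof of Theorem \ref{thm:double}]
For $m\geq0$, let $\cM_m\subset\cM$ consist of the components with $g_E(N)\geq m+\nu$. We show by induction on $\ell$ that $s_*:H_\ell(\cM_m)\to H_\ell(\cM_{m+1})$ is onto for $m\geq2\ell$ and injective for $m\geq2\ell+1$. The case $\ell=0$ shows that $s$ is bijective on components for $m\geq1$, so the theorem follows by restricting to a component.

Restrict \eqref{eq:ss}, with $Y=H$, to the part lying over $\cM_{m+1}$. By Proposition \ref{prop:cancel} we have $E^1_{p,q}=H_q(\cM_{m-p})$ for $p\leq m$. By Corollary \ref{cor:conn} we have $E^\infty_{p,q}=0$ for $2(p+q)\leq m-1$. The induction hypothesis gives $E^2_{p,q}=0$ whenever $q<\ell$, $p\geq1$ and $2q+p+1\leq m$.

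The cokernel of $s_*$ is $E^2_{-1,\ell}$. It receives higher differentials from the positions $(p,\ell-p)$ with $p\geq1$. If $m\geq2\ell$, these groups and $E^\infty_{-1,\ell}$ vanish. The kernel of $s_*$ is $E^2_{0,\ell}$. It receives higher differentials from the positions $(p,\ell+1-p)$ with $p\geq2$. If $m\geq2\ell+1$, these groups and $E^\infty_{0,\ell}$ vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:P}]
For an odd prime power $q$, let $E_q$ be a trivial thickening of the Moore space $M(\Z/q,2n)$. The corresponding $C$ has the same homotopy type, so $\{E_q,C\}\cong\Z/q$ and $\nu=1$. The double $\wH_q$ is $(2n-1)$-connected and stably parallelizable, with $H_{2n}\cong(\Z/q)^2$. By Wall's classification \cite{W3}, in the form given in \cite[Section 4]{P1}, a manifold $W$ satisfying (P) is a connected sum of such manifolds and a homotopy sphere. So $s_W$ is a composite of a homotopy equivalence and maps $s_{\wH_q}$, each applied to a manifold with $g_{E_q}\geq g$.
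\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $W$ is not a homotopy sphere. Take $E\simeq X$. Let $\cM^+\subset\cM$ consist of the components of those $N$ in which $X$ embeds, and let $A_q$ be the colimit of $H_q(\cM^+)$ under iteration of $s_{\wH}$. The inclusions $N\subset N\bs H$ induce a self-map of the spectral sequence \eqref{eq:ss} formed from $\cX^+_\bullet$. In the colimit we have $E^1_{p,q}=A_q$ for all $p\geq-1$, with $d^1$ alternately $(s_W)_*$ and zero. By Theorem \ref{thm:contractible} the abutment vanishes. Suppose that $(s_W)_*$ is bijective on $A_q$ for all $q<\ell$. Then these rows of $E^2$ vanish, so the kernel and cokernel of $(s_W)_*$ on $A_\ell$ survive to $E^\infty$ and are zero. Hence $(s_W)_*$ is bijective on every $A_\ell$.

The group $A_\ell$ is a direct sum indexed by the colimit of the sets $\pi_0(\cM^+)$, and the case $\ell=0$ shows that $s_W$ permutes this index set. So $s_W$ induces an isomorphism
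$$\operatorname*{colim}_mH_\ell(\BDiff^\partial(N\bs H^m))\longrightarrow\operatorname*{colim}_mH_\ell(\BDiff^\partial(N\bs X\bs H^m))$$
whenever $X$ embeds in $N$. Take $N=M\#W^{\#g}$ with $g\geq1$. By Theorem \ref{thm:double}, both systems consist of isomorphisms if $g_E(N)\geq2\ell+\nu+1$. For every $r$ we have $g_E(N)\geq\lfloor g/r\rfloor\,g_E(X^r)$. The first assertion and (i) now follow from Theorem \ref{thm:exist}.

In case (ii) the linking form of $W$ is strictly skew symmetric (\cite{W3}, see \cite[Lemma 4.1]{P1}), so $H_{2n}(W)\cong\Z^s\oplus G\oplus G$ with $G$ finite. Let $E_0$ be a trivial thickening of the Moore space $M(\Z^s\oplus G,2n)$, with associated manifolds $\Lambda_0$ and $\wH_0$. Both $X$ and $E_0\bs\Lambda_0$ are equivalent to complexes with cells in dimensions $0$, $2n$ and $2n+1$, and they have the same homology. So they are homotopy equivalent, and $E\cong E_0\bs\Lambda_0$. The double of $\Lambda_0$ is also $\wH_0$, so $\wH\cong\wH_0\#\wH_0$. Thus $g_{E_0}(N)\geq2g_E(N)$, and both systems consist of isomorphisms as soon as $2g_E(N)\geq2\ell+\nu(E_0)+1$. This gives (ii). \qed

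\appendix

\section{Finding Doubles in Connected Sums}\label{app:doubles}

\subsection{Multiples of a thickening}
An \emph{$m$-fold multiple} of a thickening $Y$ is a submanifold of $Y^m$ that thickens the pinch map $Y\to Y^m$. A multiple of a multiple is a multiple. In this appendix, the \emph{intersection form} of an $e$-manifold is the pairing $\rH_i\otimes\rH_{e-i}\to\Z$ in all degrees. The compression step below is a variant of Wall's suspension theorem \cite{W2}, as corrected by Aouina and Klein \cite{AK}. We prove what we need directly.

\begin{proposition}\label{prop:multiple}
Let $Y$ be a stably parallelizable thickening whose intersection form is zero. Then some $m$-fold multiple of $Y$ is trivial. Here $m$ depends only on $d$ and on the exponents $m_e$ of the torsion subgroups of $\{Y\wedge Y,S^e\}$ for $d\leq e\leq2d$.
\end{proposition}

\begin{proof}
The hypotheses and the numbers $m_e$ pass to multiples, and $Y\times D^{d+1}$ embeds in $\R^{2d+1}$. By downward induction it suffices to prove the following. If $e=d+j$ and $Y\times D^{j+1}$ embeds in $\R^{e+1}$, then $Y'\times D^j$ embeds in $\R^e$ for a $2m_e$-fold multiple $Y'$.

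Put $P=Y\times D^j$ and $J=[-1,1]$. For an embedding $h:P\times J\to\R^{e+1}$, let $\theta^\pm_h:P\times P\to S^e$ send $(x,x')$ to the direction of $h(x,\pm1)-h(x',0)$. Since $k\leq e-3$, we have $[P\times P,S^e]=\{P\wedge P,S^e\}$. Modulo torsion this group is detected by homology, on which $\theta^+_h$ and $\theta_h^-$ are the two Seifert pairings. Their difference is, up to signs, the intersection form of $P$, which is zero. So $m_e(\theta^+_h-\theta^-_h)=0$.

Reversing $J$ and reflecting $\R^{e+1}$ gives an embedding $h'$ with $\theta^+_{h'}=-\theta^-_h$. Place $m_e$ copies of $h$ and $m_e$ copies of $h'$ in disjoint round balls, and join them by bands. This gives an embedding of $P^{2m_e}\times J$ for which $\theta^+$ is the orthogonal sum of the classes of the pieces. Its restriction to $Y'\times D^j\times J$ has $\theta^+=m_e(\theta^+_h-\theta^-_h)=0$. Replacing $Y$ by $Y'$, we may assume that $\theta^+_h=0$, and we must embed $P$ in $\R^e$.

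The closed complement of $h(P\times J)$ in $S^{e+1}$ is $(c-1)$-connected and Spanier--Whitehead dual to $P$. The inclusion of $h(P\times\{1\})$ in it is adjoint to $\theta^+_h$, and is therefore null-homotopic. Choose a trivial $e$-thickening $T\subset\R^e$ homotopy equivalent to $P$, and let $C_T$ be the closed complement of $T\times J$ in $S^{e+1}$. By Theorem \ref{thm:lift} and the $h$-cobordism theorem, as in Corollary \ref{cor:trivial}, $h$ is isotopic to a diffeomorphism onto $T\times J$. So we get an embedding $\psi:P\to\partial(T\times J)$ that is an equivalence into $T\times J$ and null-homotopic in $C_T$. The inclusion of $T\times\{1\}$ has the same two properties. By the Mayer--Vietoris and K\"unneth theorems, the map $\partial(T\times J)\to(T\times J)\times C_T$ is $(2c-1)$-connected. Hence $\psi$ is homotopic to a map into $T\times\{1\}$. Finally, $\partial(T\times J)$ is obtained from $T\times\{1\}$ by attaching handles of index at least $e-k\geq c$. By Theorem \ref{thm:lift}, $P$ embeds in $T\subset\R^e$.
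\end{proof}

\subsection{Recognizing a double}
\begin{lemma}\label{lem:recognize}
Let $N$ be a closed, simply connected $d$-manifold and let $E_1,E_2\subset N$ be trivial thickenings. Suppose that Poincar\'e duality in $N$ induces isomorphisms $\rH_i(E_2)\to\rH^{d-i}(E_1)$ for all $i$. Then $\partial(E_2\times I)$ is a connected summand of $N$.
\end{lemma}

\begin{proof}
Embed $E_1$ in $S^d$, and let $V$ be obtained by gluing $D^{d+1}$ to $N\times I$ along $E_1\times\{1\}$. This is a simply connected cobordism from $N$ to a simply connected manifold $N_1$. We have
$$H_i(V,N_1)\cong H^{d+1-i}(V,N)\cong H^{d+1-i}(D^{d+1},E_1)\cong\rH^{d-i}(E_1),$$
and the resulting map from $H_i(N)$ is, up to sign, Poincar\'e duality followed by restriction. Join a copy of $E_2\times I$ in the interior of $N\times I$ to a collar of $N_1$ by a tube. By the hypothesis, the inclusion $(N_1\times I)\bs(E_2\times I)\subset V$ is a homology equivalence. Its complement is a simply connected $h$-cobordism from $N_1\#\partial(E_2\times I)$ to $N$.
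\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}
Let $\lambda$ be the intersection form on $\rH_*(X;\Q)$. We claim that there are graded endomorphisms $\alpha_i$ with $\sum_i\alpha_i^*\lambda=-\lambda$. Away from the middle degree, use the map that is $-1$ below the middle and $+1$ above it. A skew symmetric middle form is isomorphic to its negative. If the middle form is symmetric and indefinite, write its negative as $\sum_ja_jl_j^2$, for linear forms $l_j$ and non-zero rational numbers $a_j$. Choose a vector $v_j$ for which $\lambda(v_j,v_j)$ has the sign of $a_j$, and write $a_j/\lambda(v_j,v_j)=\sum_{s=1}^4q_{js}^2$ with $q_{js}\in\Q$. The maps $x\mapsto q_{js}l_j(x)v_j$ prove the claim.

The ring $[X,X]\otimes\Q$ consists of all graded endomorphisms of $\rH_*(X;\Q)$. So, for some integer $n\geq1$, each $n\alpha_i$ is induced by a self-map of $X$. Form a list consisting of $n^2$ copies of the identity, these self-maps, and the negatives of all of them. It defines a map $X\to X^s$ whose first component is the identity. The intersection form pulls back to $2n^2(\lambda+\sum_i\alpha_i^*\lambda)=0$. The stable tangent bundle pulls back to zero, because $X$ is a suspension and each map occurs together with its negative. Thicken this map and apply Proposition \ref{prop:multiple}. We obtain a trivial thickening of a map
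$$(\mathrm{id},f):X\longrightarrow X\bs X^{u}$$
for some $u\geq2$. Put $r=2u+1$. The two inclusions of $X\bs X^u$ in $W\#W^{\#u}\#W^{\#u}$ give trivial thickenings $E_1$ of $(\mathrm{id},f,0)$ and $E_2$ of $(\mathrm{id},0,f)$. They pair only through the first summand, so the hypothesis of Lemma \ref{lem:recognize} is Poincar\'e duality for $W$. Since $E_2\cong E$, we get $g_E(X^r)\geq1$.

Now let $W$ have signature zero. We claim that one value of $r$ works for every closed manifold of signature zero whose punctured form $Z$ is homotopy equivalent to some $X^a$. The middle form of $Z$ on homology modulo torsion is unimodular, and is skew symmetric or of signature zero. So it is isomorphic over $\Z$ to its negative, and a single integral $\alpha$ suffices. Choose $n$ so that $n$ times every graded endomorphism of $\rH_*(X)/\text{torsion}$ is induced by a self-map. The same $n$ works for $X^a$, and the exponents $m_e$ do not depend on $a$ either. This proves the claim. A trivial thickening homotopy equivalent to $Z$ is diffeomorphic to $E^a$, so
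$$Z^r\cong H^a\bs Z',$$
where $Z'$ is again a punctured, $(c-1)$-connected, closed manifold of signature zero.

We identify the homotopy type of $Z'$. The reduced diagonal $W\to W\wedge W$ is null-homotopic on $X$, since $k<2c$. So it factors through a map $S^d\to X\wedge X$, which is a Spanier--Whitehead duality. Thus $C\simeq X$ and $H\simeq X\vee X$, and hence $Z'\vee X^{2a}\simeq X^{ra}$. For $m\geq3$, the group $\GL_m(\{X,X\})$ is transitive on unimodular rows, so a complement to $X$ in $X^m$ is stably equivalent to $X^{m-1}$. As $r\geq5$, we may cancel $2a$ times. So $Z'\simeq X^{(r-2)a}$ stably, and therefore unstably.

We may now iterate, starting from $Z_0=X$. This gives $X^{r^j}\cong H^{a_j}\bs Z_j$ with $Z_j\simeq X^{(r-2)^j}$ and $a_{j+1}=ra_j+(r-2)^j$. Hence $a_j=\frac12(r^j-(r-2)^j)$, and $a_j/r^j$ tends to $\frac12$. \qed

\section{Definite Intersection Forms}\label{app:definite}

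We use two known results. Let $\mathbf U$ denote the even unimodular lattice of signature $(1,1)$.

\begin{theorem}[Bruinier \cite{Br}; Bergeron, Li, Millson and Moeglin {\cite[Section 8]{BLMM}}]\label{thm:picard}
Let $\bL$ be an even lattice of signature $(n,2)$, with $n\geq3$, that has $\mathbf U^2$ as a summand. Let $\Gamma$ be the group of its isometries that lie in the identity component of $O(\bL\otimes\R)$ and act trivially on $\bL^\vee/\bL$. Then $\dim H^2(\Gamma;\Q)$ is at least the dimension of the space of cusp forms of weight $\kappa=1+n/2$ for the Weil representation associated with $\bL$.
\end{theorem}

Let $\delta\geq1$ be the number of orbits of $\pm1$ on $\bL^\vee/\bL$. By the dimension formula in \cite{Br}, this space of cusp forms has dimension $\delta+\delta\kappa/12$ minus four terms, each between $0$ and $\delta$. So $\dim H^2(\Gamma;\Q)\geq n/24-3$.

\begin{theorem}[Sullivan {\cite[Section 13]{Su}}; see {\cite[Theorem 6.2]{Ha}}]\label{thm:sullivan}
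Let $N$ be a closed, simply connected, formal manifold of dimension at least $6$. There is a linear algebraic group $\mathbf G$ over $\Q$ and a homomorphism $\pi_0\Diff(N)\to\mathbf G(\Q)$ with finite kernel and arithmetic image. The action on $H^*(N;\Q)$ extends to a surjection from $\mathbf G$ to the algebraic group of ring automorphisms that fix the Pontryagin classes.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:definite}]
We may assume that $W$ is positive definite. Let $N=(S^{2m}\times S^{2m})^{\#2}\#W^{\#g}$, let $B=\BDiff^\partial(M\#W^{\#g})$, and let $G=\pi_1B$. The homotopy fibre of $B\to\BDiff^+(N)$ is the oriented frame bundle of $N$. So $G\to\pi_0\Diff^+(N)$ is onto with finite kernel, and $G$ is finitely presented by \cite{Su}. Since $N$ is $2$-connected of dimension at least $8$, the group $\pi_2\BDiff(N)$ is finitely generated \cite{Ku}, and hence so is $\pi_2B$. Thus $B$ and its finite covers have finitely generated $H_1$ and $H_2$.

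Let $g\geq2$. The unimodular lattice $H^{2m}(N)/\text{torsion}$ is the sum of $\mathbf U^2$ and a positive definite lattice. The Pontryagin class $p$ of degree $2m$, taken to be zero if $m$ is odd, lies in the definite summand. Let $\bL_0=p^\perp$, and let $\bL\subset\bL_0$ be the sublattice of vectors of even square. Then $\bL$ satisfies the hypotheses of Theorem \ref{thm:picard} with $n\geq g+1$, and $G$ acts on it. Let $\Delta\subset G$ be the preimage of $\Gamma$.

The successive quotients of $\bL\subset\bL_0\subset\bL_0^\vee\subset\bL^\vee$ are a group of order at most $2$, a cyclic group, and a group of order at most $2$. Since $G$ fixes $p$, it acts trivially on all three. So its image in the automorphism group of $\bL^\vee/\bL$ has order dividing $8$. As $O(n,2)$ has four components, $\Delta$ is normal in $G$ of index dividing $32$.

A closed $(c-1)$-connected manifold of dimension at most $4c-2$ is formal \cite{Mi}, so Theorem \ref{thm:sullivan} applies to $N$. Since $d<3c$, the only non-zero products of classes of positive degree in $H^*(N;\Q)$ lie in the top degree. So every isometry of $\bL\otimes\Q$ extends, by the identity on $p$ and in the other degrees, to a ring automorphism that fixes the Pontryagin classes. Hence the identity component of $\mathbf G$ maps onto $SO(\bL\otimes\Q)$. By the Levi decomposition, some semisimple $\Q$-subgroup $\mathbf S\subset\mathbf G$ maps to $SO(\bL\otimes\Q)$ by an isogeny. Isogenies take arithmetic subgroups to arithmetic subgroups. So the subgroup of $\Delta$ lying over $\mathbf S$ maps to $\Gamma$ with finite kernel and with image of finite index. By transfer, $H^2(\Gamma;\Q)\to H^2(\Delta;\Q)$ is injective.

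Let $B'\to B$ be the cover with fundamental group $\Delta$. Since $H^2(\Delta;\Q)$ injects into $H^2(B';\Q)$, we have
$$\dim H^2(B';\F_2)\geq\dim H^2(B';\Q)\geq g/24-3.$$
The cover is a composite of at most five double covers. By the Gysin sequence, each of these at most doubles the dimension of $H^2(-;\F_2)$. Therefore $\dim H_2(B;\F_2)\geq(g/24-3)/32$.
\end{proof}

\end{document}
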